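\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\inv}{inv}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\A}{\mathbf{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\CHA}{CH_{\mathbf{A}}}
\newcommand{\ov}{\overline}

\begin{document}

\title[0-cycles beyond rationally connected varieties]{Arithmetic of 0-cycles beyond rationally connected varieties}
\author{Claude}
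\date{Autonomous unpublished manuscript}
\thanks{\textit{Key words}: zero-cycles, Brauer--Manin obstruction, weak approximation, reciprocity laws, tori}
\thanks{\textit{MSC 2020}: 14G12 (11G35, 14C25, 14F22)}

\begin{abstract}
Let $X$ be a smooth proper geometrically integral variety over a number field $k$. Suppose that $X(K)$ is dense in the Brauer--Manin set of $X_K$ for every finite extension $K/k$. We prove that the local-global sequence $(E)$ for 0-cycles is then exact for $X$. Liang obtained this for rationally connected varieties; here no geometric hypothesis is made. We prove the corresponding implication for the Hasse principle, in every degree, under the single assumption $H^1(X,\cO_X)=0$. Torsion in the Picard group is allowed, and no finiteness of the Brauer group is assumed. Both results come from an unconditional theorem, which approximates adelic 0-cycles orthogonal to the Brauer group by norms of unobstructed adelic points.
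\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection*{Two local-global problems}
Throughout, $X$ is a smooth, proper, geometrically integral variety over a number field $k$, and $X_v=X_{k_v}$. Manin's pairing with $\Br(X)$ cuts out a closed set $X(\A_k)^{\Br}$ of adelic points, which contains $X(k)$. The pairing extends to families of local 0-cycles \cite{CT95}. For points and for 0-cycles alike, one asks how well the global objects account for the local families orthogonal to $\Br(X)$.

\subsection*{The sequence $(E)$}
Let $CH_0'(X_v)$ be $CH_0(X_v)$ if $v$ is finite, and its quotient by the norms from $\bar k_v$ if $v$ is archimedean. Write $M^\wedge=\varprojlim_n M/n$ and
$$\CHA(X)=\prod_v CH_0'(X_v)^\wedge .$$
A conjecture of Colliot-Th\'el\`ene, Sansuc, Kato and Saito (see \cite{CT95}, \cite{Wi}) predicts that the complex
$$CH_0(X)^\wedge\to \CHA(X)\to \Hom(\Br(X),\Q/\Z)\leqno(E)$$
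is always exact. We denote the kernel of the second arrow by $\CHA(X)^{\Br}$.

\subsection*{From rational points to 0-cycles}
Liang \cite{Li} compared the following five properties. Each is required for \emph{every} finite extension $K/k$.
\begin{description}
\item[(pt-HP)] If $X(\A_K)^{\Br}\neq\emptyset$, then $X(K)\neq\emptyset$.
\item[(pt-WA)] The set $X(K)$ is dense in $X(\A_K)^{\Br}$.
\item[(0cyc-HP)] If some family of local 0-cycles of degree $1$ is orthogonal to $\Br(X_K)$, then $X_K$ has a 0-cycle of degree $1$.
\item[(0cyc-WA)] Given such a family $(z_w)$, an integer $n\geq1$ and finitely many places $w$, some 0-cycle of degree $1$ on $X_K$ equals $z_w$ in $CH_0(X_{K_w})/n$ at these places.
\item[(Exact)] The sequence $(E)$ is exact for $X_K$.
\end{description}
The last property implies the two preceding ones \cite[Theorem A]{Li}. Liang proved (pt-HP)$\Rightarrow$(0cyc-HP) and (pt-WA)$\Rightarrow$(0cyc-WA) when $NS(\ov X)$ is torsion-free and $H^1(X,\cO_X)=H^2(X,\cO_X)=0$. He proved (0cyc-WA)$\Rightarrow$(Exact) when $X$ is rationally connected.

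His method has since been adapted to K3 surfaces by Ieronymou \cite{Ie21}, and to Kummer varieties and certain products by Balestrieri and Newton \cite{BN}; see also \cite{Ie22}. Liang, Liu and Zhang \cite{LLZ} give a version for symmetric powers when $\Pic(\ov X)$ is torsion-free and $\Br(X)/\Br(k)$ is finite. For Enriques surfaces, Balestrieri and Berg \cite{BB} work with an \'etale-Brauer obstruction for 0-cycles. Closest to our Theorem C is a result of Balestrieri, Greven, Newton, Sankar, Santicola and Trip \cite{BG+}, established in the proof of their Theorem 1.8. They show that norms of Brauer--Manin points generate a dense subgroup of the Brauer--Manin set for 0-cycles, provided that this set is open and that
$$\Br(X)/\Br(k)\to\Br(X_K)/\Br(K)$$
is onto for sufficiently general $K$.

Two difficulties limit this approach. If $H^2(X,\cO_X)\neq0$, the transcendental Brauer group is not known to be finite in general. If $\Pic(\ov X)$ has torsion, the algebraic Brauer group is infinite modulo constants and grows with $K$. Its unramified part then involves class groups that vary with the field $K$ which one is trying to construct.

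\subsection*{Main results}
We remove all geometric hypotheses for weak approximation, and all but one for the Hasse principle.

\begin{thmA}
For every smooth, proper, geometrically integral variety over a number field, \emph{(pt-WA)} implies \emph{(Exact)}, and hence \emph{(0cyc-HP)} and \emph{(0cyc-WA)}.
\end{thmA}

\begin{thmB}
Suppose that $H^1(X,\cO_X)=0$.
\begin{enumerate}
\item The property \emph{(pt-HP)} implies \emph{(0cyc-HP)}, and also its analogue for 0-cycles of any degree $\delta\in\Z$.
\item The properties \emph{(0cyc-WA)} and \emph{(Exact)} are equivalent.
\end{enumerate}
\end{thmB}

Call an extension $K/k$ of degree $d$ \emph{generic} if its Galois closure has group $S_d$. The two theorems rest on the next one, which makes no assumption on rational points.

\begin{thmC}
Let $z\in\CHA(X)^{\Br}$, let $m,n\geq1$, and let $S$ be a finite set of places of $k$.
\begin{enumerate}
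\item There are generic extensions $K/k$ of arbitrarily large degree with a point $x\in X(\A_K)$ that is orthogonal to $\Br(X_K)[m]$ and satisfies
$$(N_{K/k}x)_v=z_v\quad\text{in }CH_0'(X_v)/n\quad\text{for all }v\in S.$$
\item If $H^1(X,\cO_X)=0$, one can take $x\in X(\A_K)^{\Br}$.
\end{enumerate}
\end{thmC}

We do not prove (pt-HP)$\Rightarrow$(0cyc-HP) when $H^1(X,\cO_X)\ne0$; see \S\ref{remarks} for what we obtain in that case. In Theorem A, weak approximation includes the archimedean places, as in \cite{Li}. We use those places to show that (pt-WA) forces $H^1(X,\cO_X)=0$.

\subsection*{Plan of the article}
Section \ref{prelim} fixes notation. In \S\ref{regular} we assume $H^1(X,\cO_X)=0$. We show that Brauer classes of bounded order suffice over all generic extensions of large degree, and we deduce $(E)$ from approximation. In \S\ref{laws} we prove that every reciprocity law on a suitable torsor under a torus comes from a Brauer class. This is what overcomes the difficulty with class groups. The main results are proved in \S\ref{main}, and \S\ref{remarks} contains some remarks.

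\section{Conventions and preliminaries}\label{prelim}

We write $\Gamma_k=\Gal(\bar k/k)$ and $\ov V=V_{\bar k}$. The group $\Br_1(V)$ is the kernel of $\Br(V)\to\Br(\ov V)$, and $A_0$ is the degree zero part of $CH_0$. Local pairings $\langle\cdot,\cdot\rangle$ take values in $\Q/\Z$ through the local invariants. We fix a closed point $P_0$ of $X$ and denote its degree by $c$.

There is a birational morphism $X'\to X$ with $X'$ smooth and projective. Over every extension of $k$, it induces isomorphisms on $CH_0$, $\Br$ and $H^1(\cO)$. Thus Theorem C and Proposition \ref{toE} for $X'$ imply the same statements for $X$. \emph{Until \S\ref{proofAB}, we assume that $X$ is projective.}

\subsection{0-cycles}
Let $V$ be a variety over a field $F$, let $A$ be a finite \'etale $F$-algebra, and let $P\in V(A)$. We denote by $[P]\in Z_0(V)$ the direct image of the fundamental cycle of $\Spec A$. Every effective 0-cycle has this form in characteristic $0$. For $x\in V(\A_K)$ with components $x_v\in V(K\otimes_k k_v)$, we put $N_{K/k}x=([x_v])_v$.

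For a finite extension $F/k_v$, evaluation of a Brauer class is locally constant on $V(F)$. So is the map $X(F)\to CH_0(X_v)/n$ given by $P\mapsto[P]$ \cite[Lemme 1.8]{Wi}. We refer to both facts as \emph{continuity}. Once a model of $V$ is chosen, a local 0-cycle is \emph{integral} if it is a combination of integral points. Note also that $\CHA(X)/n=\prod_vCH_0'(X_v)/n$.

\subsection{Curves and a moving lemma}
We use Bertini's theorem in the following form \cite{KA}. In characteristic $0$, let $Z$ be a smooth open subset of a geometrically integral projective variety of positive dimension, with complement of codimension at least $2$. Then any finite set of closed points of $Z$ lies on a smooth, projective, geometrically integral curve in $Z$. This curve can be cut out by $\dim Z-1$ forms of any sufficiently large degree.

The next lemma is standard; compare \cite[\S3]{CT00}.

\begin{lem}\label{moving}
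In characteristic $0$, let $f:V\to C$ be a dominant morphism of smooth, projective, geometrically integral varieties, where $C$ is a curve. Let $y,R\in Z_0(V)$ with $\deg R>0$. For all large $j$, the cycle $y+jR$ is rationally equivalent to an effective cycle $y'$ such that $f_*y'$ is reduced.
\end{lem}

\begin{proof}
Choose a smooth geometrically integral curve in $V$ which dominates $C$ and contains the supports of $y$ and $R$. On it, $y+jR$ is very ample for large $j$. The pairs of distinct geometric points of this curve with the same image in $C$ form a family of dimension at most $1$. Each pair imposes two conditions on $|y+jR|$. So a general member is reduced and contains no such pair.
\end{proof}

\subsection{Generic extensions}
A generic extension has no proper intermediate field. It is therefore linearly disjoint from every Galois extension of $k$ that does not contain it.

\begin{lem}\label{generic}
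For every generic $K/k$ of sufficiently large degree, $\Br(\ov X)^{\Gamma_K}=\Br(\ov X)^{\Gamma_k}$.
\end{lem}

\begin{proof}
Comparison with Betti cohomology gives an integer $b\geq2$ with $\dim\Br(\ov X)[p]\leq b$ for all primes $p$. Choose primes $\ell_2>\ell_1>b$, and let $K$ be generic of degree $d\geq\ell_2(b+1)$. It suffices to show that $K$ does not lie in the splitting field of $\Br(\ov X)[r]$ for any $r$.

Otherwise the simple group $A_d$ is a subquotient of $\Aut(\Br(\ov X)[p^s])$ for some $p$ and $s$. The automorphisms that are trivial on the $p$-torsion form a $p$-group, so $A_d$ is a subquotient of $GL_b(\mathbb F_p)$. Take $\ell\in\{\ell_1,\ell_2\}$ different from $p$. As $\ell>b$, every $\ell$-subgroup of $GL_b(\mathbb F_p)$ is diagonalizable over $\ov{\mathbb F}_p$, so it is abelian with at most $b$ generators. But $A_d$ contains $(\Z/\ell)^{b+1}$, a contradiction.
\end{proof}

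\section{Brauer groups and exactness of $(E)$ when $H^1(X,\cO_X)=0$}\label{regular}

In this section we assume $H^1(X,\cO_X)=0$. Thus $\Pic(\ov X)$ is finitely generated.

\subsection{A uniform bound for the local pairings}
For rational points and torsion-free $\Pic(\ov X)$, the constancy of evaluation maps at almost all places is due to Bright and Newton \cite[Theorem D]{BrN}, after Colliot-Th\'el\`ene and Skorobogatov \cite{CTSkb}. We need a bound for 0-cycles that holds at all places.

\begin{prop}\label{bound}
There is an integer $N\geq1$ such that $N\Br(X_v)$ is orthogonal to $A_0(X_v)$ for every place $v$.
\end{prop}

\begin{proof}
At archimedean places the integer $2$ works. We find one integer that works at almost all finite places, and then an integer for each finite place. Let $p$ be the residue characteristic of $v$.

\emph{Almost all places.} Discarding finitely many $v$, we may assume that $p>2$, that $k_v/\Q_p$ is unramified, and that $X_v$ has a smooth projective model $\cX$ whose special fibre $Y$ satisfies $H^1(Y,\cO_Y)=H^0(Y,\Omega^1_Y)=0$. This uses Hodge symmetry and semicontinuity. Let $j:X_v\to\cX$ and $i:Y\to\cX$ be the inclusions. Since $R^1j_*\Gm=0$, the $\ell$-torsion of $R^2j_*\Gm$ is $R^2j_*\mu_\ell$. For $\ell\neq p$ it vanishes by purity.

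For $\ell=p$, write $k_v(\mu_p)=k_v(\varpi)$ with $\varpi^{p-1}=-p$. The Galois group of this extension acts on $\varpi$ and on $\mu_p$ by the Teichm\"uller character $\omega$. Hence $i^*R^2j_*\mu_p$ is the $\omega$-eigenspace of the sheaf $i^*R^2j_*\mu_p^{\otimes2}$ formed over $k_v(\varpi)$. By Bloch and Kato \cite[Corollary 1.4.1]{BK86}, the latter sheaf has a finite filtration with graded pieces $gr^0,\dots,gr^{p-1}$ as follows. The piece $gr^0$ is generated by the symbols $\{u,u'\}$ and $\{u,\varpi\}$, where $u,u'$ are units on $\cX$. For $1\leq s\leq p-1$, there is an isomorphism $\Omega^1_Y\simeq gr^s$ given by $a\,du/u\mapsto\{1+\varpi^sa,u\}$. The Galois group therefore acts on $gr^s$ by $\omega^s$. It follows that $i^*R^2j_*\mu_p\simeq\Omega^1_Y$, which has no non-zero global section.

Thus $H^0(\cX,R^2j_*\Gm)$ is torsion-free, and $\Br(X_v)=H^2(\cX,j_*\Gm)$. The sequence $0\to\Gm\to j_*\Gm\to i_*\Z\to0$ now gives an exact sequence
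$$\Br(\cX)\to\Br(X_v)\to H^1(Y,\Q/\Z).$$
Let $t$ be the order of the torsion subgroup of $\Pic(\ov X)$. The group $H^1(\ov Y,\Q/\Z)$ has no $p$-torsion because $H^1(Y,\cO_Y)=0$. By smooth proper base change it is killed by $t$. Hence $t\Br(X_v)\subset\Br(\cX)+\Br(k_v)$, and this sum is orthogonal to $A_0(X_v)$.

\emph{A fixed place, classes of order prime to $p$.} By de Jong \cite{dJ}, $X_v$ has a projective alteration with strictly semistable reduction over a finite extension of $k_v$. By Saito and Sato \cite[Theorem 9.7]{SS}, the group $A_0$ of this alteration is the sum of a finite group and a group divisible by all integers prime to $p$. Pull back and push forward: a non-zero multiple of $A_0(X_v)$ lies in a subgroup divisible by all integers prime to $p$. Such a subgroup is orthogonal to all classes of order prime to $p$.

\emph{A fixed place, $p$-primary classes.} The groups $H^i(X_v,\mu_{p^s})$ are finite. So the image of $H^2(X_v,\Q_p(1))$ has finite index in the $p$-primary part of $\Br(X_v)$. We show that this image is orthogonal to $A_0(X_v)$. By Bertini's theorem, it is enough to show that each $a\in H^2(X_v,\Q_p(1))$ gives a constant Brauer class on each smooth, projective, geometrically integral curve $C\subset X_v$.

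Multiples in $\Q_p$ of Chern classes vanish in the Brauer group. After subtracting such a multiple of a hyperplane class, we may assume that the geometric class $\bar a$ vanishes on $\ov C$. Then $a|_C$ defines a class $\varepsilon\in H^1(k_v,V_pJ)$, where $J$ is the Jacobian of $C$. Since $H^1(\ov X_v,\Q_p)=0$, there is an exact sequence
$$0\to V_pJ\to H^2_c(\ov X_v\setminus\ov C,\Q_p(1))\to H^2(\ov X_v,\Q_p(1))\to H^2(\ov C,\Q_p(1)).$$
Up to sign, $\varepsilon$ is the coboundary of $\bar a$ \cite[Lemma 9.5]{Ja}. The second term is a de Rham representation \cite{Ki}, so $\varepsilon\in H^1_g(k_v,V_pJ)$. By \cite[Example 3.11]{BK90}, this space is spanned by the Kummer image of $J(k_v)$, and hence by that of $\Pic^0(C)$. Thus $a|_C$ is the sum of a constant class and a $\Q_p$-combination of Chern classes, as required.
\end{proof}

\subsection{Comparison of Brauer--Manin sets}
The next statement takes the place of the comparison of Brauer groups in \cite[\S3.1]{Li}.

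\begin{prop}\label{uniform}
There is an integer $m\geq1$ with the following property. For every generic $K/k$ of sufficiently large degree, each point of $X(\A_K)$ orthogonal to $\Br(X_K)[m]$ is orthogonal to $\Br(X_K)$.
\end{prop}

\begin{proof}
Let $N$ be as in Proposition \ref{bound}. For $x\in X(\A_K)$, the family $c\,N_{K/k}x-[K:k]P_0$ has degree $0$ at every place. So $x$ is orthogonal to $cN\Br(X)$. It remains to find $m$, independent of $K$, such that
$$\Br(X_K)=\Br(X_K)[m]+cN\Br(X)+\Br(K),$$
where the last two groups stand for their images.

Put $G=\Br(\ov X)^{\Gamma_k}$. By Lemma \ref{generic}, we may assume that $G=\Br(\ov X)^{\Gamma_K}$. The map $\Br(X)\to G$ has finite cokernel \cite[Th\'eor\`eme 2.1]{CTSka}. Moreover $G$ is torsion and each $G[p]$ is finite, so $G/r$ is finite for all $r\geq1$. The image of $cN\Br(X)$ therefore has finite index in $G$. Choose $m_1$ such that this image and $G[m_1]$ generate $G$. Since $\Pic(\ov X)$ is finitely generated, some $m_2\geq 1$ kills $H^1(K,\Pic(\ov X))$ for all $K$, and so kills $\Br_1(X_K)/\Br(K)$.

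Let $\beta\in\Br(X_K)$. After subtracting an element of $cN\Br(X)$, we may assume that $m_1m_2\beta$ is constant. Put $m=2m_1m_2$. The group $2\Br(K)$ is divisible, so $m\beta=m\gamma$ for some $\gamma\in\Br(K)$. Then $\beta-\gamma\in\Br(X_K)[m]$.
\end{proof}

\subsection{From approximation to exactness}
For rationally connected varieties, the following is proved in \cite[\S3.5]{Li} by an argument of Wittenberg. That argument uses the finite exponent of the groups $A_0(X_v)$ and their vanishing for almost all $v$. Neither is available here.

\begin{prop}\label{toE}
Suppose that for every $z\in\CHA(X)^{\Br}$, every $n\geq1$ and every finite set $S$ of places, some $y\in CH_0(X)$ equals $z_v$ in $CH'_0(X_v)/n$ for all $v\in S$. Then $(E)$ is exact for $X$.
\end{prop}

\begin{proof}
We first pass from $S$ to all places. Fix $n$. Let $S_0$ be a finite set containing the archimedean places and those dividing $n$, outside which $X$ has a smooth projective model $\cX$. Denote its closed fibres by $Y_v$. For $v\notin S_0$, specialization identifies $CH_0(X_v)/n$ with $CH_0(Y_v)/n$ \cite[Corollary 0.10]{SS}. The latter is dual to $H^1(Y_v,\Z/n)$ by unramified class field theory \cite{KS}. Under these identifications, a class in $H^2(X,\mu_n)$ is evaluated through its residue. In the localization sequence
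$$H^2(X,\mu_n)\to\bigoplus_{v\notin S_0}H^1(Y_v,\Z/n)\to H^3(\cX,\mu_n),$$
the last group is finite. So the elements of $\CHA(X)/n$ that vanish on $S_0$ and are orthogonal to $\Br(X)[n]$ form a finite group. Choose a finite set $S\supset S_0$ such that this group injects into $\prod_{v\in S}CH'_0(X_v)/n$. The hypothesis, applied to this $S$, gives
\begin{equation}\label{modn}
\CHA(X)^{\Br}\subset CH_0(X)+n\,\CHA(X)\qquad\text{for all }n\geq1.
\end{equation}

Let $N$ be as in Proposition \ref{bound} and put $N'=2cN$. We claim that
\begin{equation}\label{rees}
\CHA(X)^{\Br}\cap nN'\CHA(X)\subset n\,\CHA(X)^{\Br}.
\end{equation}
Let $nN'z$ be orthogonal to $\Br(X)$. It is in particular orthogonal to $\Br(k)$, and $\widehat\Z$ is torsion-free. So the $z_v$ with $v$ finite all have the same degree $\delta\in\widehat\Z$. At these places $cz_v-\delta P_0$ has degree $0$. For any $r\geq1$, represent it modulo $rc$ by a cycle and subtract a multiple of $rP_0$. This shows that it is congruent modulo $r$ to an element of $A_0(X_v)$. Hence $2N(cz-\delta P_0)$ is orthogonal to $\Br(X)$. So is $N'z$, which proves \eqref{rees}.

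By \eqref{modn} and \eqref{rees}, we have $\CHA(X)^{\Br}=CH_0(X)+n\,\CHA(X)^{\Br}$ for all $n$. Starting from $z_1\in\CHA(X)^{\Br}$, write successively $z_j=y_j+(j+1)z_{j+1}$ with $y_j\in CH_0(X)$ and $z_{j+1}\in\CHA(X)^{\Br}$. The series $\sum_j j!\,y_j$ converges in $CH_0(X)^\wedge$, and its image is $z_1$.
\end{proof}

\section{Reciprocity laws on torsors under tori}\label{laws}

\subsection{Definition}
Let $V$ be a smooth geometrically integral $k$-variety. Consider a family $\psi$ of homomorphisms $\psi_v:Z_0(V_v)\to\Q/\Z$, all killed by one positive integer. For a finite extension $F/k_v$ and $P\in V(F)$, put $\psi_F(P)=\psi_v([P])$. We call $\psi$ a \emph{reciprocity law} if the following hold.
\begin{enumerate}
\item[(R1)] Each $\psi_F$ is locally constant, and $\psi_F=0$ if $F\simeq\mathbb C$.
\item[(R2)] For almost all $v$, the map $\psi_v$ vanishes on integral cycles.
\item[(R3)] For every finite $K/k$ and every $P\in V(K)$, one has $\sum_w\psi_{K_w}(P)=0$.
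\end{enumerate}
A class $\beta\in\Br(V)$ defines a law by $\psi_F(P)=\inv_F\beta(P)$. Laws can be pulled back along morphisms and restricted to finite extensions of $k$. On an adelic point, or on a family of local cycles which is integral almost everywhere, the value of $\psi$ is the sum of the local values.

\subsection{Split tori}

\begin{lem}\label{Gm}
Let $k$ be totally imaginary. Every reciprocity law on $\Gm=\Spec k[t^{\pm1}]$ is defined by a class $\gamma+\chi\cup t$, with $\gamma\in\Br(k)$ and $\chi\in H^1(k,\Q/\Z)$.
\end{lem}

\begin{proof}
For a monic $f\in k_v[t]$ with $f(0)\ne0$, let $\psi_v(f)$ be the value of $\psi_v$ on its divisor of zeros. This is locally constant near a separable polynomial, by (R1) and Krasner's lemma.

Let $v$ be finite, and let $f,f'$ be separable, with the same degree and the same constant term. Choose a monic $g\in k[t]$ close to $f$. Let $\Sigma$ be the set of finite places other than $v$ at which (R2) fails, or at which $g$ is not integral with unit constant term. By strong approximation off the archimedean places, there is a monic $g'\in k[t]$ with $g'(0)=g(0)$ which is close to $f'$ at $v$, close to $g$ on $\Sigma$, and integral at the other finite places. Then $g$ and $g'$ have the same local values at all places other than $v$. By (R3), $\psi_v(f)=\psi_v(f')$.

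Let $A$ be an \'etale $k_v$-algebra and let $u\in A^*$. One can move $u$ slightly, keeping its norm fixed, so that it generates $A$. Hence $\psi_v([u])$ depends only on $\dim A$ and on $N_{A/k_v}u$. Comparing $(a,b)$ with $(ab,1)$, we see that $\chi_v(a)=\psi_v([a]-[1])$ is a character of $k_v^*$. Comparing $u\in F^*$ with $(N_{F/k_v}u,1,\dots,1)$, we get
$$\psi_F(u)=\chi_v(N_{F/k_v}u)+[F:k_v]\,\psi_v([1]).$$
By (R1)--(R3), the $\chi_v$ form an id\`ele class character of finite order, and the $\psi_v([1])$ are the invariants of an element of $\Br(k)$. Class field theory concludes the proof.
\end{proof}

The next lemma is in the spirit of Moore's uniqueness theorem for reciprocity laws \cite{Mo}. We write $(\cdot,\cdot)_n$ for the symbol attached to a fixed primitive $n$-th root of unity.

\begin{lem}\label{split}
Let $k$ be totally imaginary and contain $\mu_n$. Every reciprocity law on $\Gm^r$ killed by $n$ is defined by a class
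\begin{equation}\label{shape}
\gamma+\sum_i\chi_i\cup t_i+\sum_{i<j}c_{ij}(t_i,t_j)_n .
\end{equation}
The coefficients $c_{ij}\in\Z/n$ are determined by the law.
\end{lem}

\begin{proof}
Setting some coordinates equal to $1$ and using inclusion-exclusion, we reduce to a law $\psi$ that vanishes whenever one coordinate is $1$. Lemma \ref{Gm} covers $r\leq1$, so let $r\geq2$.

Let $K/k$ be finite and let $a\in(K^*)^{r-1}$. Lemma \ref{Gm} over $K$ gives a unique $h_K(a)\in K^*/K^{*n}$ such that
$$\psi_{K_w}(a,u)=\inv_w(h_K(a),u)_n\qquad\text{for all $w$ and all }u\in K_w^*.$$
Every finite extension $F$ of $k_v$ is some $K_w$. By density, each $\psi_F$ is a homomorphism in the last variable. By symmetry, it is a homomorphism in each variable.

Suppose $r=2$. Then $h_K$ is an endomorphism of $K^*/K^{*n}$, and $h_K(a)$ is a local $n$-th power wherever $a$ is one. By Chebotarev's theorem and Kummer theory, $h_K(a)\in\langle a\rangle$ for all $a$. An element $a_0$ of order $n$ generates a direct summand. Applying $h_K$ to $a_0$, $a$ and $a_0a$, for $a$ in a complement, shows that $h_K$ is a scalar $c_K\in\Z/n$. At a finite place with $K_w=k_v$ we find $c_K=c_k$. So $\psi$ is defined by $c_k(t_1,t_2)_n$.

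Suppose $r\geq3$, and fix $a_3,\dots,a_r\in K^*$. The resulting law on $\Gm^2$ over $K$ is a multiple of $(t_1,t_2)_n$. It vanishes at any finite place where $a_3$ is an $n$-th power, so this multiple is zero. By density, $\psi=0$.

The last assertion holds because the Hilbert symbol has order $n$ at each finite place.
\end{proof}

\subsection{The general case}

\begin{thm}\label{reciprocity}
Let $E$ be a $k$-torsor under a torus $Q$, and suppose that $H^3(k,\bar k[E]^*)=0$. Then every reciprocity law $\psi$ on $E$ is defined by an element of $\Br(E)$.
\end{thm}

\begin{proof}
\emph{Step 1: we may assume that $\psi$ vanishes over a finite extension.}
Let $n$ kill $\psi$. Choose a totally imaginary finite Galois extension $L/k$ containing $\mu_n$ such that $E_L\simeq\Gm^r$. Over $L$, the law is defined by a class $\beta_L$ of the form \eqref{shape}. Each Galois conjugate of $t_i$ is a constant times a monomial. So each conjugate of $\beta_L$ is again of the form \eqref{shape}. It defines the same law, hence has the same coefficients $c_{ij}$. The image of $\beta_L$ in $\Br(\ov E)$ is therefore $\Gamma_k$-invariant.

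Since $\Pic(\ov E)=0$ and $H^3(k,\bar k[E]^*)=0$, the Hochschild--Serre spectral sequence lifts this image to $\Br(E)$. Subtract the lift from $\psi$ and enlarge $L$. We may then assume that $\psi_F=0$ whenever $L$ embeds in $F$ over $k$.

\smallskip
Let $\Lambda=\bar k[E]^*/\bar k^*$ be the character group of $Q$. For every number field $K\supset k$ we have $H^3(K,\Gm)=0$, so $\Br_1(E_K)/\Br(K)=H^2(K,\Lambda)$. Choose a finite subgroup $B_0\subset\Br_1(E)$ which maps onto the subgroup $H^2(\Gal(L/k),\Lambda)$ of $H^2(k,\Lambda)$.

\smallskip
\emph{Step 2: if $K/k$ is linearly disjoint from $L$, and $x\in E(\A_K)$ is orthogonal to $B_0$, then $\psi(x)=0$.}
Put $L'=LK$. The point $x$ defines a character of $H^2(K,\Lambda)$. This character vanishes on $H^2(\Gal(L'/K),\Lambda)$, the kernel of restriction to $L'$. It is therefore induced by a character of $H^2(L',\Lambda)$. As $Q_{L'}$ is split and the Artin map is onto, every character of $H^2(L',\Lambda)$ is cup product with an element of $Q(\A_{L'})$. By the projection formula, there is $y\in Q(\A_{L'})$ such that $N_{L'/K}(y)\cdot x$ is orthogonal to $\Br_1(E_K)$.

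By (R1) and (R2), there is an open subgroup $\mathcal U\subset Q(\A_{L'})$ such that translation by $N_{L'/K}\,\mathcal U$ changes none of the local values $\psi_{K_w}(x_w)$. Let $\Sigma$ be the set of finite places of $L'$ lying over places of $k$ that split completely in $L$. It has density $1$ in $L'$. By Chebotarev's theorem, the id\`eles supported on $\Sigma$ generate the finite group $Q(\A_{L'})/Q(L')\mathcal U$. Multiplying $y$ by an element of $Q(L')$, we may therefore assume that it is the product of an element of $\mathcal U$ and an id\`ele supported on $\Sigma$. The law vanishes at the places of $K$ below $\Sigma$. Hence $x'=N_{L'/K}(y)\cdot x$ satisfies $\psi(x')=\psi(x)$.

For a torsor under a torus, the rational points are dense among the adelic points orthogonal to $\Br_1$, provided that archimedean points are replaced by their connected components. This is due to Sansuc \cite[Corollaire 8.7]{Sa} for the existence of a point, and to Harari \cite[Th\'eor\`eme 2]{Ha08} for density. As $\psi$ is locally constant on $E(\A_K)$, condition (R3) gives $\psi(x')=0$.

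\smallskip
\emph{Step 3: conclusion.}
Let $\mathcal Z$ be the group of families $(z_v)$ of local 0-cycles on $E$ that all have the same degree and are integral almost everywhere. Let $z\in\mathcal Z$ be orthogonal to $B_0$. We show that $\psi(z)=0$, following the method of \cite[\S3.2]{Li}.

Let $n$ now kill both $\psi$ and $B_0$. Choose a finite set $S$, containing the archimedean places, such that outside $S$ the cycle $z_v$ is integral, $E$ has an integral $k_v$-point, and $\psi$ and $B_0$ vanish on integral cycles. Let $R$ be a closed point of $E$. For $v\in S$, add to $z_v$ the negative part of $z_v$ multiplied by $n\deg R$, and then a suitable multiple of $nR$. We obtain effective cycles of a common degree $d>0$. Write them as $[x_v]$, with $x_v\in E(A_v)$ and $A_v$ an \'etale $k_v$-algebra.

By weak approximation and Krasner's lemma, there is a field $K$ of degree $d$ over $k$ with $K\otimes k_v\simeq A_v$ for $v\in S$. We may require it to be totally ramified at one further place that is unramified in $L$. Then $K$ is linearly disjoint from $L$. Complete the $x_v$ by integral points to $x\in E(\A_K)$. This point is orthogonal to $B_0$, and Step 2 gives $\psi(z)=\psi(x)=0$.

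Since $B_0$ is finite, $\psi$ agrees on $\mathcal Z$ with an element of $B_0$. Subtract this element. Then $\psi_v$ kills the cycles of degree $0$, so $\psi_v=a_v\deg$ with $a_v\in\Q/\Z$. The element $a_v$ is determined modulo $I_v^{-1}\Z$, where $I_v$ is the index of $E_v$, and it is zero for almost all $v$. If $I$ is the least common multiple of the $I_v$, then $\mathcal Z$ contains a family of degree $I$. So $I\sum_va_v=0$, and we can choose the $a_v$ with $\sum_va_v=0$. By (R1), $a_v=0$ for complex $v$ and $2a_v=0$ for real $v$. Thus the $a_v$ are the invariants of an element of $\Br(k)$, and this element defines $\psi$.
\end{proof}

\section{Brauer--Manin obstruction, from 0-cycles to adelic points}\label{main}

We no longer assume $H^1(X,\cO_X)=0$. Fix $z$, $m$, $n$ and $S$ as in Theorem C. We are free to enlarge $S$ and to replace $n$ by a multiple.

In \S\ref{torsor} we build a family of abelian coverings of $X$, on which the $m$-torsion Brauer classes of all the $X_K$ are controlled by one finite group. In \S\ref{descent} we lift $z$ to this family, above a global cycle of the base. In \S\ref{curve} and \S\ref{proofC} we move the lift into a single fibre.

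\subsection{A torsor over $X$}\label{torsor}
Put $M=\Pic(\ov X)[m]$. Choose a non-empty finite family of finite extensions $k_i/k$ and line bundles $\mathcal L_i$ on $X_{k_i}$ with the following properties.
\begin{enumerate}
\item[(a)] The geometric classes of the $\mathcal L_i$ generate $M$.
\item[(b)] For each real place $v$, every line bundle on $X_v$ with geometric class in $M$ comes from some $\mathcal L_i$ through a $k$-embedding $k_i\to k_v$.
\end{enumerate}
Condition (b) involves finitely many bundles. Each is defined over the real closure of $k$ in $k_v$, because that field has the same Galois group and the same Brauer group as $k_v$.

The $\mathcal L_i$ define a torsor $g:W\to X$ under $T=\prod_iR_{k_i/k}\Gm$. The variety $W$ is open in a vector bundle over $X$, and $g$ is surjective on points with values in any field. The type $\widehat T\to\Pic(\ov X)$ of this torsor, in the sense of \cite{CTS87}, has image $M$. So $M$ dies in $\Pic(\ov W)$. Let $\Lambda$ be the kernel of the type, and let $T\to Q$ be the isogeny dual to $\Lambda\subset\widehat T$.

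A non-trivial torsion line bundle on $\ov X$ has no non-zero section. Hence $\bar k[W]=\bigoplus_{\lambda\in\Lambda}\bar k\,u_\lambda$, where $u_\lambda$ is a unit of weight $\lambda$. Thus $E=\Spec k[W]$ is a torsor under $Q$. Let $\pi:W\to E$ be the natural map. Then $(g,\pi):W\to X\times E$ is a torsor under the kernel of $T\to Q$, so it is finite \'etale of degree $|M|$. The map $\pi$ is therefore smooth and projective. Its fibres are geometrically connected because $\pi_*\cO_W=\cO_E$. Every fibre has a 0-cycle of degree $c_0=c|M|$.

\begin{lem}\label{B}
\begin{enumerate}
\item We have $H^3(k,\bar k[E]^*)=0$.
\item There is a finite subgroup $B\subset\Br(W)$ such that, for every generic $K/k$ of sufficiently large degree,
$$g^*\big(\Br(X_K)[m]\big)\subset B+\pi^*\Br(E_K)\quad\text{in }\Br(W_K).$$
\end{enumerate}
\end{lem}

\begin{proof}
(1) Put $U=\bar k[E]^*=\bar k[W]^*$. As $H^3(k,\Gm)=0$, the group $H^3(k,U)$ injects into $H^3(k,\Lambda)$. The latter is killed by $2$, since $k(\sqrt{-1})$ has strict cohomological dimension $2$. It therefore injects into $H^3(k,\Lambda/2)$, which equals $\bigoplus_{v\text{ real}}H^3(k_v,\Lambda/2)$; see \cite{NSW} for these facts. It is thus enough to show that $H^3(k_v,\bar k_v[W]^*)=0$ for real $v$.

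By periodicity, this group is $H^1(k_v,\bar k_v[W]^*)$, the kernel of $\Pic(W_v)\to\Pic(\ov W_v)$. Any element of this kernel comes from a line bundle on $X_v$ whose geometric class lies in $M$. By (b), such a bundle is trivial on $W_v$.

(2) In the derived category of discrete $\Gamma_k$-modules, consider the map
$$R_X=\tau_{[1,2]}R\Gamma(\ov X,\mu_m)\longrightarrow R_W=\tau_{[1,2]}R\Gamma(\ov W,\Gm).$$
On $H^1$ it is the zero map $M\to\Pic(\ov W)$. So its composite with $M[-1]\to R_X$ is zero. It therefore factors through a morphism $\iota:H[-2]\to R_W$, where $H=H^2(\ov X,\mu_m)$ is finite. For every $K$ there is an exact sequence
$$H^2(K,U)\to\Br(W_K)\to H^2(K,R_W)\to H^3(K,U).$$
By (1), some finite subgroup $B$ of the torsion group $\Br(W)$ maps onto $\iota(H^{\Gamma_k})$.

For generic $K$ of large degree we have $H^{\Gamma_K}=H^{\Gamma_k}$. Lift a class of $\Br(X_K)[m]$ to $H^2(X_K,\mu_m)$. Its image in $H^2(K,R_W)$ lies in $\iota(H^{\Gamma_K})$, so it is the image of some $b\in B$. The difference in $\Br(W_K)$ comes from $H^2(K,U)$, and hence from $\Br(E_K)$.
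\end{proof}

From now on we assume that $n$ kills $B$. We let $T$ act on $W$ and on $E$ by
$$t*x=t^{n^2}\cdot x .$$

\begin{lem}\label{invariant}
Each $b\in B$ has the same pull-back to $T\times W$ under the action $*$ and under the projection.
\end{lem}

\begin{proof}
Lift $b$ to $H^2(W,\mu_n)$. Let $\kappa\in H^2(T\times W,\mu_n)$ be the difference of its pull-backs under the original action and under the projection. It vanishes on $\{1\}\times W$. The $n$-th power map of $T$ induces zero on $H^i(\ov T,\mu_n)$ for $i>0$. So it raises the Leray filtration for $T\times W\to W$ by one step. The pull-back of $\kappa$ under the $n^2$-th power map therefore comes from $W$. It vanishes on $\{1\}\times W$, so it is zero.
\end{proof}

\subsection{Lifting the cycle}\label{descent}
Enlarge $S$ so that it contains the archimedean places and so that, outside $S$, the following hold. The map $\pi$ extends to a smooth proper morphism of models with geometrically connected fibres, and $B$ extends to the model of $W$. For $v\notin S$, the fibre of $\pi$ over an integral point then has a 0-cycle of degree $1$, by the Lang--Weil estimates and Hensel's lemma. So every integral cycle on $E_v$ lifts to an integral cycle on $W_v$, on which $B$ vanishes.

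\begin{prop}\label{lift}
There exist a non-zero finite \'etale $k$-algebra $A$, a point $P\in E(A)$, a finite set $S'\supset S$ outside which $P$ is integral, and, for $v\in S'$, elements $t_v\in T(A\otimes k_v)$ and $u_v\in Z_0(W_v)$, such that:
\begin{enumerate}
\item $\pi_*u_v=[t_v*P]$ in $Z_0(E_v)$ for all $v\in S'$;
\item $g_*u_v=z_v$ in $CH'_0(X_v)/n$ for all $v\in S$;
\item $\sum_{v\in S'}\langle u_v,b\rangle=0$ for all $b\in B$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\mathcal I_v\subset Z_0(E_v)$ be the group of integral cycles if $v\notin S$, and $0$ if $v\in S$. Consider the discrete group
$$G=\bigoplus_vZ_0(E_v)/\mathcal I_v\ \oplus\ \bigoplus_{v\in S}CH'_0(X_v)/n\ \oplus\ \Hom(B,\Q/\Z).$$
Let $G_0$ be the subgroup generated by the following elements:
\begin{enumerate}
\item[(i)] $(N_{K/k}(t*P),0,0)$, where $K/k$ is finite, $P\in E(K)$, and $t\in T(\A_K)$ has almost all components equal to $1$;
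\item[(ii)] $(\pi_*u,\,g_*u,\,\langle u,\cdot\rangle)$, where $u\in Z_0(W_v)$ for some place $v$, the middle entry being $0$ if $v\notin S$.
\end{enumerate}
We claim that $\zeta=(0,(z_v)_{v\in S},0)$ lies in $G_0$. It suffices to show that every character $G/G_0\to\Q/\Z$ vanishes on $\zeta$.

Write such a character as $((\psi_v),(\varphi_v),b)$ with $b\in B$, and put $\varphi_v=0$ for $v\notin S$. The generators (ii) give
\begin{equation}\label{relation}
\psi_v(\pi_*u)+\varphi_v(g_*u)+\langle u,b\rangle=0\qquad\text{for all $v$ and all }u\in Z_0(W_v).
\end{equation}
We check that $\psi$ is a reciprocity law on $E$. As $c_0Z_0(E_v)\subset\pi_*Z_0(W_v)$, it is killed by $nc_0$. Complex points lift to $W$, so \eqref{relation} shows that $\psi$ vanishes on them. Condition (R2) holds by the definition of $G$, and (R3) follows from (i) with $t=1$.

For local constancy, let $F/k_v$ be finite. Each orbit of $T(F)$ in $E(F)$ under $*$ is open. The algebraic closure of $k$ in $F$ is dense, and it is henselian, real closed or algebraically closed. So the orbit contains a point $P$ defined over a number field $K\subset F$. We may take $K$ dense in $F$, so that $F=K_w$. The generators (i) with $t$ supported at $w$ show that $\psi_F$ is constant on the orbit. This proves (R1).

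By Lemma \ref{B}(1) and Theorem \ref{reciprocity}, $\psi$ is defined by some $\beta\in\Br(E)$. By \eqref{relation}, the class $\pi^*\beta+b$ vanishes on $W(k_v)$ for all $v\notin S$. By Harari's theorem \cite[Th\'eor\`eme 2.1.1]{Ha94}, a class with this property extends to every smooth compactification of $W$. One such compactification is a projective bundle over $X$. Hence $\pi^*\beta+b=g^*\alpha$ with $\alpha\in\Br(X)$. Since $g_*$ is onto on local cycles, \eqref{relation} gives $\varphi_v=-\langle\cdot,\alpha\rangle$ for every $v$. Therefore
$$\sum_{v\in S}\varphi_v(z_v)=-\sum_v\langle z_v,\alpha\rangle=0,$$
which proves the claim.

Write $\zeta$ as a sum of generators of type (ii), minus an integral combination of generators of type (i). The product of a generator of type (i) by $nc_0$ is a sum of generators of type (ii). So we may assume that the combination is non-empty and has positive coefficients. Let $A$ be the product of the fields $K$ that occur, repeated according to their coefficients. This gives $P$, $(t_v)$ and $(u_v)$, with $t_v=1$ and $u_v=0$ for almost all $v$. Choose $S'\supset S$ outside which $P$ is integral, $t_v=1$ and $u_v=0$. Then (2) and (3) hold, and (1) holds modulo $\mathcal I_v$. Adding suitable integral cycles to the $u_v$ for $v\in S'\setminus S$ gives (1) exactly, and preserves (2) and (3).
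\end{proof}

\subsection{Passing to a fibration over a curve}\label{curve}
The $u_v$ need not be effective, and the fibres over $P$ may have no local points. To correct this we need a complete curve in the base. We first replace $E$ by a variety which contains many complete curves, using the construction of Godeaux and Serre.

Let $\mathsf V$ be a faithful representation of $T$, and put $\PP=\PP(\mathsf V\oplus\mathsf V\oplus k^2)$. Let $\Phi\subset T$ be the finite kernel of the action $*$ on $E$. Every eigenspace of a non-trivial element of $\Phi(\bar k)$ has codimension at least $2$. So the open set $\PP^\circ$ on which $\Phi$ acts freely has a complement of codimension at least $2$. Let $T$ act diagonally, by $*$ on the first factor, and put
$$Z=(E\times\PP^\circ)/T,\qquad Y=(W\times\PP^\circ)/T.$$
The variety $Z$ is a twist of $\PP^\circ/\Phi$. It is a smooth open subset of a projective twist of $\PP/\Phi$, with complement of codimension at least $2$. The variety $Y$ is obtained by descent along the $T$-torsor $E\times\PP^\circ\to Z$, and is finite \'etale over $X\times Z$. We denote its projections by $g:Y\to X$ and $f:Y\to Z$.

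The $T$-torsor $W\times\PP^\circ\to Y$ has sections locally for the Zariski topology. By Lemma \ref{invariant}, the pull-backs of $b\in B$ along these sections agree on overlaps. By purity they define a class $b_Y\in\Br(Y)$, and by the same lemma its pull-back to $W\times\PP^\circ$ is $b$.

For any field $K\supset k$, a point $\theta\in Z(K)$ lifts to some $(P',\xi)\in(E\times\PP^\circ)(K)$, by Hilbert's Theorem 90. This gives an isomorphism
\begin{equation}\label{fibre}
f^{-1}(\theta)\simeq\pi^{-1}(P')\quad\text{over $X_K$, taking each $b_Y$ to $b$.}
\end{equation}

\begin{prop}\label{oncurve}
There exist a smooth, projective, geometrically integral curve $C\subset Z$, a divisor $D$ on $C$, and cycles $y_v\in Z_0(V_v)$ for all $v$, where $V=f^{-1}(C)$, such that:
\begin{enumerate}
\item $f_*y_v$ is linearly equivalent to $D$ for all $v$;
\item $g_*y_v=z_v$ in $CH'_0(X_v)/n$ for all $v\in S$;
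\item for each $b\in B$, the values $\langle y_v,b_Y\rangle$ vanish outside $S'$ and have sum $0$.
\end{enumerate}
\end{prop}

\begin{proof}
Take the data of Proposition \ref{lift}, and write $A_v=A\otimes k_v$. Let $\rho:\PP^\circ_A\to Z_A$ be the \'etale map sending $\xi$ to the class of $(P,\xi)$. Fix $o\in\PP^\circ(k)$. For $v\in S'$, let $u'_v$ be the image of $u_v\times\{o\}$ in $Z_0(Y_v)$, and put $\eta_v=\rho(t_v^{-1}o)\in Z(A_v)$. Then $f_*u'_v=[\eta_v]$.

Fix a projective embedding of the above compactification of $Z$, and a large integer $e\geq\dim_kA$. Let $\mathcal H$ be the variety of $(\dim Z-1)$-tuples $h$ of forms of degree $e$ which cut out on this compactification a smooth geometrically integral curve $C_h$ contained in $Z$. It is open in an affine space. Let $c_1$ be the common degree of these curves, and let $\mathcal J\to\mathcal H$ be their relative Jacobian. For each $v\in S'$, Bertini's theorem gives $h_v\in\mathcal H(k_v)$ such that $C_{h_v}$ contains the image of the support of $u'_v$. In particular $\eta_v\in C_{h_v}(A_v)$.

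The varieties $f^{-1}(C_h)$ form a smooth family over $\mathcal H$. By the implicit function theorem, $u'_v$ deforms continuously to a cycle $u'_v(h)$ on $f^{-1}(C_h)$, for $h$ in a neighbourhood $\Omega_v$ of $h_v$. We take $\Omega_v$ so small that neither the class of $g_*u'_v(h)$ in $CH_0(X_v)/n$ nor the values $\langle u'_v(h),b_Y\rangle$ depend on $h$.

Let $\mathcal N_v$ be the set of pairs $(h,\eta)$, with $h\in\Omega_v$ and $\eta\in C_h(A_v)$, such that the class of $f_*u'_v(h)-[\eta]$ lies in $nc_0c_1\,\mathcal J_h(k_v)$. This set is open, since multiplication by $nc_0c_1$ on $\mathcal J$ is \'etale. It contains $(h_v,\eta_v)$. Move $\eta_v$ slightly along $C_{h_v}$, so that it becomes a closed immersion $\Spec A_v\to Z_v$. Since $\rho$ is \'etale, the new point is $\rho(\xi_v)$ for some $\xi_v\in\PP^\circ(A_v)$. Thus $(h_v,\rho(\xi_v))\in\mathcal N_v$.

Now consider the $k$-variety of pairs $(h,\xi)\in\mathcal H\times R_{A/k}\PP^\circ_A$ such that $\rho(\xi)$ is a closed immersion with image in $C_h$. Any $\dim_kA$ distinct geometric points impose independent conditions on forms of degree $e$. So this variety is open in a vector bundle over an open subset of $R_{A/k}\PP_A$, and it satisfies weak approximation. It therefore has a $k$-point $(h,\xi)$ with $(h,\rho(\xi))\in\mathcal N_v$ for all $v\in S'$. Put $C=C_h$ and $D=[\rho(\xi)]$.

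Let $v\in S'$. Since $C$ has a divisor of degree $c_1$, this integer kills $\mathcal J_h(k_v)/\Pic^0(C_v)$. Hence $f_*u'_v(h)-D$ is linearly equivalent to $nc_0a_v$ for some divisor $a_v$ on $C_v$. By \eqref{fibre}, $c_0a_v=f_*\tilde a_v$ for some $\tilde a_v\in Z_0(V_v)$. Put $y_v=u'_v(h)-n\tilde a_v$.

Let $v\notin S'$. The fibre of $f$ over $\rho(\xi)$ is $\pi^{-1}(P)$, and $P$ is integral at $v$. Let $y_v$ correspond to an integral cycle on this fibre that has degree $1$ over each factor of $A_v$. Then $f_*y_v=D$ and $\langle y_v,b_Y\rangle=0$. The three properties now follow from Proposition \ref{lift}.
\end{proof}

\subsection{Proof of Theorem C}\label{proofC}
What remains is the fibration method over a curve, as in \cite{CT00}. The map $f:V\to C$ is smooth and projective, with geometrically integral fibres. Choose a finite set $S''\supset S'$ such that, for $v\notin S''$ and every finite extension $F/k_v$, the classes $b_Y$ vanish on $V(F)$ and the map $V(F)\to C(F)$ is onto. This is possible by spreading out, the Lang--Weil estimates and Hensel's lemma.

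Let $R$ be a closed point of $V$, and let $j$ be large. By Lemma \ref{moving}, for each $v\in S''$ the cycle $y_v+jnR$ is rationally equivalent to an effective cycle $y'_v$ with $f_*y'_v$ reduced. The divisors $f_*y'_v$ are $k_v$-points of the projective space $|D+jnf_*R|$. This linear system is very ample, and its degree $d$ is as large as we wish. The monodromy group of its general member is $S_d$ \cite[Chapter III, \S1]{ACGH}. Hilbert's irreducibility theorem with weak approximation \cite[Theorem 1.3]{Ek} gives a member which is a closed point $\theta$, with $K=k(\theta)$ generic of degree $d$, and which is as close as we wish to $f_*y'_v$ for all $v\in S''$.

Since $f_*y'_v$ is reduced, each point of $y'_v$ has the same residue field as its image. By Krasner's lemma and the implicit function theorem, the fibre $f^{-1}(\theta)$ has a point $x_v$ over $K\otimes k_v$ such that $[x_v]$ is close to $y'_v$. At the places of $K$ not above $S''$, choose arbitrary local points of the fibre. We obtain an adelic point $\tilde x$ of the $K$-variety $f^{-1}(\theta)$.

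By continuity and Proposition \ref{oncurve}, $\tilde x$ is orthogonal to all the $b_Y$, and $x=g(\tilde x)\in X(\A_K)$ satisfies $(N_{K/k}x)_v=z_v$ in $CH'_0(X_v)/n$ for $v\in S$. By \eqref{fibre} and Lemma \ref{B}(2), every element of $\Br(X_K)[m]$ pulls back to $f^{-1}(\theta)$ as the sum of some $b_Y$ and a constant class. So $x$ is orthogonal to $\Br(X_K)[m]$. This proves (1).

For (2), apply (1) with the integer $m$ of Proposition \ref{uniform}.\qed

\subsection{Proof of Theorems A and B}\label{proofAB}
Now $X$ is only assumed to be proper. The hypotheses of both theorems pass to finite extensions of $k$, so it suffices to prove the conclusions over $k$.

\begin{proof}[Proof of Theorem B]
(1) Let $z$ be a family of local 0-cycles of degree $\delta$ which is orthogonal to $\Br(X)$. Apply Theorem C(2) with $n=c$ and with $S$ containing a finite place. We get a field $K$ with $X(\A_K)^{\Br}\neq\emptyset$ and $[K:k]\equiv\delta\pmod c$. By (pt-HP), there is a point $P\in X(K)$. Adding a multiple of $P_0$ to $[P]$ gives a 0-cycle of degree $\delta$.

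(2) We have recalled that (Exact) implies (0cyc-WA). Conversely, assume (0cyc-WA). Given $z$, $n$ and $S$, take $K$ and $x$ as in Theorem C(2). The point $x$ is a family of local 0-cycles of degree $1$ on $X_K$, orthogonal to $\Br(X_K)$. So some 0-cycle on $X_K$ agrees with it modulo $n$ at the places above $S$. The direct image of this cycle on $X$ equals $z_v$ in $CH'_0(X_v)/n$ for $v\in S$. Proposition \ref{toE} now applies.
\end{proof}

\begin{lem}\label{q0}
The property \emph{(pt-WA)} implies $H^1(X,\cO_X)=0$.
\end{lem}

\begin{proof}
Suppose that $H^1(X,\cO_X)\neq0$. After a finite extension, $k$ is totally imaginary, $X(k)\neq\emptyset$, and there is a non-constant morphism $a:X\to J$ to a simple abelian variety all of whose $\bar k$-endomorphisms are defined over $k$. For such a variety, Mazur and Rubin \cite[Theorem 1.2]{MR} construct finite extensions $K\neq k$ with $J(K)=J(k)$.

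Let $w\neq w'$ be two places of such a field $K$ above the same complex place $v$, so that $K_w=K_{w'}=k_v$. Every $x$ in the closure of $X(K)$ satisfies $a(x_w)=a(x_{w'})$ in $J(k_v)$. But $X(\A_K)^{\Br}$ is non-empty, and it is stable under arbitrary changes of the component at $w$. This contradicts (pt-WA).
\end{proof}

\begin{proof}[Proof of Theorem A]
By Lemma \ref{q0}, $H^1(X,\cO_X)=0$. Given $z$, $n$ and $S$, take $K$ and $x$ as in Theorem C(2). By (pt-WA), there is $P\in X(K)$ close to $x$ at the places above $S$. By continuity, $[P]=z_v$ in $CH'_0(X_v)/n$ for $v\in S$. Proposition \ref{toE} shows that $(E)$ is exact.
\end{proof}

\section{Remarks on the main results}\label{remarks}

\subsection{}
Suppose that $H^1(X,\cO_X)=0$. To reach the conclusions over $k$, we used the arithmetic hypotheses only for generic extensions of large degree. Moreover, the proof of Theorem A then only needs density of rational points after archimedean points are replaced by their connected components.

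\subsection{}
Under the same assumption, the Brauer--Manin obstruction for 0-cycles can be read off from rational points. There is a family of local 0-cycles of degree $\delta$ orthogonal to $\Br(X)$ if and only if $\delta$ is divisible by
$$\gcd\{[K:k]\ :\ X(\A_K)^{\Br}\neq\emptyset\}.$$
One direction follows by taking norms. The other follows from the congruence $[K:k]\equiv\delta\pmod c$ in the proof of Theorem B.

\subsection{}
We leave open the implication (pt-HP)$\Rightarrow$(0cyc-HP) when $H^1(X,\cO_X)\neq0$. For such varieties, Theorem C(1) and the proof of Theorem B(1) give (0cyc-HP), in every degree, under a uniform version of (pt-HP). This version asks for one integer $m$ such that, for every $K$, the existence of an adelic point orthogonal to $\Br(X_K)[m]$ implies $X(K)\neq\emptyset$. By compactness, (pt-HP) provides such an $m$ for each $K$ separately. The missing ingredient is the independence of $K$, which Proposition \ref{uniform} supplies for generic extensions when $H^1(X,\cO_X)=0$.

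\end{document}
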